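\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Star}{\mathcal{S}_0}
\newcommand{\Conv}{\mathcal{K}_{(0)}}
\DeclareMathOperator{\supp}{supp}

\title[Real and complex $L_p$-intersection bodies]{Convexity and Sharp Inequalities for\\ Real and Complex $L_p$-Intersection Bodies}
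\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Busemann intersection inequality is established, with all cases of equality, for complex $L_p$-intersection bodies in the full range $-2<p<1$ and for real $L_p$-intersection bodies in the full range $-1<p<1$. For negative $p$, both results are derived from a sharp Hausdorff--Young inequality for homogeneous functions, which also solves the problem of Koldobsky, Paouris and Zymonopoulou on the volume of $k$-intersection bodies. In addition, complex $L_p$-intersection bodies of $\Sp^1$-invariant convex bodies are shown to be convex for all $p>-2$, answering a question of Ellmeyer and Hofst\"atter.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Star(\RR^d)$, $d\geq2$, be the set of star bodies in $\RR^d$, that is, of compact sets $K$, star-shaped about the origin, whose radial function $\rho_K(x)=\max\{\lambda\geq0:\lambda x\in K\}$ is positive and continuous on $\RR^d\setminus\{0\}$. Lutwak's intersection body $\I K$ (see~\cite{Lutwak1988}) is the star body whose radius in direction $u\in\Sp^{d-1}$ is, up to normalization, the volume $V_{d-1}(K\cap u^\perp)$. Two theorems of Busemann are at the core of its theory. The convexity theorem~\cite{Busemann1949} says that $\I K$ is convex if $K$ is convex and origin-symmetric. The intersection inequality~\cite{Busemann1953,Petty1961} says that origin-symmetric ellipsoids maximize $V_d(\I K)$ when $V_d(K)$ is fixed.

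The intersection body is the normalized limit, as $p\to-1^+$, of the $L_p$-intersection bodies (see \cite{Gardner1999,Haberl2008,Haberl2006}), given for non-zero $p>-1$ by
\begin{align*}
 \rho_{\I_pK}(u)^{-p}=\int_K|\langle x,u\rangle|^p\,dx,\quad u\in\RR^d\setminus\{0\}.
\end{align*}
Berck~\cite{Berck2009} extended the convexity theorem to this whole family. In $\CC^n\cong\RR^{2n}$, $n\geq2$, with Hermitian product $x\cdot u=\sum_jx_j\overline{u_j}$, Koldobsky, Paouris and Zymonopoulou~\cite{KPZ2013} defined the complex intersection body $\I_cK$ of a star body $K$ which is $\Sp^1$-invariant ($cK=K$ whenever $|c|=1$) by
\begin{align}\label{eq:defIc}
 \pi\rho_{\I_cK}(u)^2=V_{2n-2}(\{x\in K:x\cdot u=0\}),\quad u\in\Sp^{2n-1},
\end{align}
and found the complex form of the convexity theorem.

\begin{theorem}[\cite{KPZ2013}]\label{thm:KPZ}
 The complex intersection body of a convex, $\Sp^1$-invariant star body is convex.
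\end{theorem}

The two directions were joined by Ellmeyer and Hofst\"atter~\cite{EH}, building on Haberl's complex centroid bodies~\cite{Haberl2019}. Let $\Conv(\CC)$ be the set of convex bodies in $\CC$ with the origin as an interior point, and let $h_C$ be the support function of $C\in\Conv(\CC)$. For non-zero $p>-2$, the \emph{complex $L_p$-intersection body} of $K\in\Star(\CC^n)$ is the star body given by
\begin{align*}
 \rho_{\I_{C,p}K}(u)^{-p}=\int_Kh_C(x\cdot u)^p\,dx,\quad u\in\CC^n\setminus\{0\}.
\end{align*}
It was shown in \cite{EH} that $\I_c$ is the normalized limit of $\I_{C,p}$ as $p\to-2^+$. For convex, $\Sp^1$-invariant $K$, it was also shown there that $\I_{C,p}K$ is convex if $p\geq-1$, and has pseudo-convex interior if $-2<p<-1$. Convexity in the latter range was left open, and our first result settles it.

\begin{MainTheorem}\label{mthm:convex}
 Suppose that $C\in\Conv(\CC)$ and that $p>-2$ is non-zero. Then $\I_{C,p}K$ is convex for every convex, $\Sp^1$-invariant $K\in\Star(\CC^n)$.
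\end{MainTheorem}

\noindent
In Section~\ref{sec:counterConv} we show that, in the new range, origin-symmetry of $K$ is not enough.

\medskip

The main subject of this article is the intersection inequality. Its analogue for $\I_p$, $p\geq1$, including the equality cases, is due to Lutwak and Zhang~\cite{Lutwak1997}. For $p<1$, the best result so far was obtained by Adamczak, Paouris, Pivovarov and Simanjuntak.

\begin{theorem}[\cite{APPS}]\label{thm:APPS}
 Let $0<p<1$, or let $-1<p<0$ be such that $d/|p|\in\NN$. Then origin-symmetric ellipsoids maximize $V_d(\I_pK)$ among all $K\in\Star(\RR^d)$ of given volume.
\end{theorem}

\noindent
This covers a discrete set of negative exponents; the remaining ones are recorded as open in the recent article \cite{LMZ}. In \cite{EH}, the corresponding inequality for $\I_{C,p}$, with $C$ origin-symmetric, was derived from Theorem~\ref{thm:APPS} and Busemann's inequality by comparing $\I_{C,p}K$ with $\I_pK$. That argument inherits the integrality condition and does not reach $p<-1$, and the maximizers were identified only for $p=-1$. Our second result removes all three restrictions. Here, $B^d$ is the Euclidean unit ball, $\kappa_d$ is its volume, and an origin-symmetric Hermitian ellipsoid is an image of $B^{2n}$ under $\mathrm{GL}(n,\CC)$.

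\begin{MainTheorem}\label{mthm:complex}
 Suppose that $C\in\Conv(\CC)$ is origin-symmetric and that $-2<p<1$ is non-zero. Then every $K\in\Star(\CC^n)$ satisfies
 \begin{align}\label{eq:complexIneq}
  V_{2n}(\I_{C,p}K)\,V_{2n}(K)^{\frac{2n+p}{p}}\leq V_{2n}(\I_{C,p}B^{2n})\,\kappa_{2n}^{\frac{2n+p}{p}},
 \end{align}
 with equality if and only if $K$ is an origin-symmetric Hermitian ellipsoid.
\end{MainTheorem}

\noindent
There is no value of $p$ for which the symmetry of $C$ can be dropped, see Section~\ref{sec:counterIneq}. Our method also completes the real case.

\begin{MainTheorem}\label{mthm:real}
 Suppose that $-1<p<1$ is non-zero. Then every $K\in\Star(\RR^d)$ satisfies
 \begin{align}\label{eq:realIneq}
  V_d(\I_pK)\,V_d(K)^{\frac{d+p}{p}}\leq V_d(\I_pB^d)\,\kappa_d^{\frac{d+p}{p}},
 \end{align}
 with equality if and only if $K$ is an origin-symmetric ellipsoid.
\end{MainTheorem}

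For $p<0$, both theorems follow from one inequality for the Fourier transform $\widehat\phi(y)=\int\phi(x)e^{-2\pi i\langle x,y\rangle}dx$. Let $\sigma$ be the uniform probability measure on $\Sp^{d-1}$. For $f\in L_1(\sigma)$ and $0<s<d$, the homogeneous extension
\begin{align*}
 f_{(s)}(x)=|x|^{-s}f(x/|x|),\quad x\in\RR^d\setminus\{0\},
\end{align*}
is locally integrable and defines a tempered distribution. For $0<q<d$, the Fourier transform of $|x|^{q-d}$ is $b_{d,q}|y|^{-q}$, with a constant $b_{d,q}>0$.

\begin{MainTheorem}\label{mthm:fourier}
 Suppose that $0<q<d/2$. For every complex-valued $f\in L_{d/(d-q)}(\sigma)$ there is a unique $\F_qf\in L_{d/q}(\sigma)$ such that
 \begin{align}\label{eq:defF}
  \widehat{f_{(d-q)}}=b_{d,q}\,(\F_qf)_{(q)},
 \end{align}
 and it satisfies
 \begin{align}\label{eq:fourierIneq}
  \|\F_qf\|_{L_{d/q}(\sigma)}\leq\|f\|_{L_{d/(d-q)}(\sigma)}.
 \end{align}
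 Equality holds if and only if $f=\lambda\rho_E^{d-q}$ almost everywhere, for some $\lambda\in\CC$ and some origin-symmetric ellipsoid $E$.
\end{MainTheorem}

\noindent
In contrast to \cite{APPS}, we use no symmetrization. We write a homogeneous function as a superposition of dilates of a function which is Gaussian along each ray. One part of the superposition is then controlled by the Babenko--Beckner inequality, applied with all exponents at once, and the rest by Plancherel's theorem. The same estimate yields Theorem~\ref{mthm:real} for $p>0$.

\medskip

Theorem~\ref{mthm:fourier} also applies to Koldobsky's $k$-intersection bodies (see \cite[Ch.~4]{Koldobsky2005}). For origin-symmetric $K,L\in\Star(\RR^d)$, one calls $L$ the $k$-intersection body of $K$ if $V_k(L\cap W)=V_{d-k}(K\cap W^\perp)$ for all $k$-dimensional subspaces $W$. Koldobsky, Paouris and Zymonopoulou~\cite{KPZ2011} asked for an analogue of Busemann's inequality in this setting and proved a non-sharp bound. Using the Fourier transform, spherical harmonics and interpolation, Yaskin~\cite{Yaskin} solved the problem for bodies close to the ball and improved the general bound for $k$ proportional to $d$. We obtain the complete answer.

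\begin{MainCorollary}\label{mcor:kInt}
 Suppose that $1\leq k<d/2$ and that $L$ is the $k$-intersection body of $K$. Then
 \begin{align*}
  \left(\frac{V_d(L)}{\kappa_d}\right)^{k}\leq\left(\frac{\kappa_{d-k}}{\kappa_k}\right)^{d}\left(\frac{V_d(K)}{\kappa_d}\right)^{d-k},
 \end{align*}
 with equality if and only if $K$ is an origin-symmetric ellipsoid.
\end{MainCorollary}

\noindent
Exchanging $K$ and $L$ gives the reverse inequality for $d/2<k<d$.

\section{Convexity}

In this section, we prove Theorem~\ref{mthm:convex} and examine its invariance assumption. The remaining sections are independent of it. Throughout, $\DD$ is the closed unit disk in $\CC$ and $\langle x,u\rangle=\Re(x\cdot u)$ for $x,u\in\CC^n$.

\subsection{Proof of Theorem~\ref{mthm:convex}}

We will express $\I_{\DD,p}K$ through the complex intersection body of $K\times\DD\subseteq\CC^{n+1}$. In the real setting, applying Busemann's theorem in a higher dimension is a familiar device, see, e.g., \cite{CEFPP}. Besides Theorem~\ref{thm:KPZ}, we need the following theorem of Ball~\cite{Ball1988} (see \cite{Gardner1998} for $q<1$).

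\begin{theorem}[\cite{Ball1988,Gardner1998}]\label{thm:Ball}
 Suppose that $q>0$ and that $g:\RR^d\to[0,\infty)$ is even and log-concave with $0<\int g<\infty$. Then $u\mapsto\left(\int_0^\infty t^{q-1}g(tu)\,dt\right)^{-1/q}$ is a norm on $\RR^d$.
\end{theorem}

\begin{proposition}\label{prop:BallRep}
 Suppose that $K\in\Star(\CC^n)$ is convex and $\Sp^1$-invariant. Then there exists a bounded, compactly supported, even, log-concave function $\tau$ on $\CC^n$, positive near the origin, such that
 \begin{align*}
  \int_K|x\cdot u|^{-q}dx=\frac{2\pi q}{2-q}\int_0^\infty t^{q-1}\tau(tu)^{2-q}dt
 \end{align*}
 for all $0<q<2$ and $u\in\CC^n\setminus\{0\}$.
\end{proposition}
\begin{proof}
 The body $M=K\times\DD$ is convex and $\Sp^1$-invariant, so $N=\rho_{\I_cM}^{-1}$ is a norm on $\CC^{n+1}$ by Theorem~\ref{thm:KPZ}. Let $w=(u,s)$ with $s>0$. By \eqref{eq:defIc}, the section of $M$ by the complex hyperplane orthogonal to $w$ has volume $\pi|w|^2N(w)^{-2}$. This section is the image of $\{x\in K:|x\cdot u|\leq s\}$ under the map $x\mapsto(x,-(x\cdot u)/s)$, which multiplies $2n$-dimensional volume by $1+|u|^2/s^2=|w|^2/s^2$. Hence,
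 \begin{align}\label{eq:slab}
  V_{2n}(\{x\in K:|x\cdot u|\leq s\})=\pi s^2N(u,s)^{-2}.
 \end{align}

 As $M$ is invariant under the unitary map $(x,z)\mapsto(x,-z)$, the convex function $s\mapsto N(u,s)$, $s\in\RR$, is even, and thus non-decreasing for $s\geq0$. Put
 \begin{align*}
  \tau(u)=\max\{s\geq0:N(u,s)\leq1\}\quad\text{if }N(u,0)\leq1,
 \end{align*}
 and $\tau(u)=0$ otherwise. Since $N$ is a norm, $\tau$ is even, bounded, positive near the origin, and concave on the convex body $\{N(\cdot,0)\leq1\}$. In particular, it is log-concave. For $s>0$, we have $N(u,s)\leq1$ exactly if $s\leq\tau(u)$, so that
 \begin{align*}
  N(u,s)^{-2}=2\int_0^\infty t\,\mathbf{1}_{\{tN(u,s)\leq1\}}dt=2\int_0^\infty t\,\mathbf{1}_{\{ts\leq\tau(tu)\}}dt.
 \end{align*}
 By the layer cake formula, \eqref{eq:slab} and Fubini's theorem,
 \begin{align*}
  \int_K|x\cdot u|^{-q}dx=\pi q\int_0^\infty s^{1-q}N(u,s)^{-2}ds=2\pi q\int_0^\infty t\int_0^{\tau(tu)/t}s^{1-q}ds\,dt,
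 \end{align*}
 and it remains to evaluate the inner integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:convex}]
 The case $p>0$ is contained in \cite[Thm.~B]{EH}, so let $q=-p\in(0,2)$. Substituting $cx$ for $x$ and averaging over $c\in\Sp^1$ gives
 \begin{align*}
  \rho_{\I_{C,p}K}(u)^q=\frac1{2\pi}\int_{\Sp^1}h_C(c)^{-q}dc\int_K|x\cdot u|^{-q}dx.
 \end{align*}
 By Proposition~\ref{prop:BallRep} and Theorem~\ref{thm:Ball} with $g=\tau^{2-q}$, the function $\rho_{\I_{C,p}K}^{-1}$ is a norm.
\end{proof}

\subsection{Counterexamples without $\Sp^1$-invariance}\label{sec:counterConv}

For $-1\leq p<1$ and suitable $C$, examples of non-convex bodies $\I_{C,p}K$ with $K$ convex were given in \cite{EH}. In the remaining range, such examples exist for every $C$.

\begin{proposition}
 Suppose that $C\in\Conv(\CC)$ and $-2<p\leq-1$. Then there is a convex, origin-symmetric $K\in\Star(\CC^n)$ for which $\I_{C,p}K$ is not convex.
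\end{proposition}
\begin{proof}
 Let $q=-p$ and $K_\varepsilon=\{x\in\CC^n:|\Re x_j|\leq1,\ |\Im x_j|\leq\varepsilon\text{ for all }j\}$, and let $m_\varepsilon(u)$ be the mean value of $|x\cdot u|^{-q}$ over $K_\varepsilon$. Since $q\geq1$,
 \begin{align*}
  m_\varepsilon(e_1)=m_\varepsilon(ie_2)\geq\int_0^1(s^2+\varepsilon^2)^{-q/2}ds\to\infty,\quad\varepsilon\to0^+.
 \end{align*}
 For fixed $\Im x_1$ and $\Im x_2$, the number $x\cdot(e_1+ie_2)=x_1-ix_2$ is uniformly distributed in a square of area $4$. Therefore $m_\varepsilon(e_1+ie_2)\leq1+\frac14\int_\DD|z|^{-q}dz<\infty$. The gauge function of $V_{2n}(K_\varepsilon)^{-1/q}\I_{C,p}K_\varepsilon$ agrees with $m_\varepsilon^{-1/q}$ up to factors bounded above and below in terms of $C$. For small $\varepsilon$, it thus violates the triangle inequality for $e_1$ and $ie_2$.
\end{proof}

\section{Proof of Theorem~\ref{mthm:fourier} and Corollary~\ref{mcor:kInt}}

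In this section, we first recall two facts from Fourier analysis. We then prove Proposition~\ref{prop:key}, on which all our inequalities rest, and deduce Theorem~\ref{mthm:fourier} from it.

\subsection{Background from Fourier analysis}

We write $\|\cdot\|_s$ for the norm of $L_s(\RR^d)$, $(\phi,\psi)=\int\phi\overline\psi\,dx$ for the inner product of $L_2(\RR^d)$, and $\gamma(x)=e^{-\pi|x|^2}$, so that $\widehat\gamma=\gamma$. The sharp Hausdorff--Young inequality is due to Babenko~\cite{Babenko1961} and Beckner~\cite{Beckner1975}, and its equality cases to Lieb~\cite{Lieb1990}; see also \cite[Thm.~5.7]{LiebLoss}.

\begin{theorem}[\cite{Beckner1975,Lieb1990}]\label{thm:Beckner}
 Suppose that $1<s<2$ and $1/s+1/s'=1$. Every non-zero $\phi\in L_1(\RR^d)\cap L_s(\RR^d)$ satisfies
 \begin{align*}
  \|\widehat\phi\|_{s'}/\|\phi\|_s\leq\|\gamma\|_{s'}/\|\gamma\|_s.
 \end{align*}
 Equality holds if and only if $\phi(x)=\lambda e^{\ell(x)}\gamma(Ax)$ almost everywhere, where $\lambda\in\CC\setminus\{0\}$, $A\in\mathrm{GL}(d,\RR)$ and $\ell:\RR^d\to\CC$ is real-linear.
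\end{theorem}

Next, let $P$ be a harmonic polynomial, homogeneous of degree $j$, and let $0<q<d$. By the formulas of Hecke and Bochner (see \cite[Ch.~IV, Thms.~3.4 and 4.1]{SteinWeiss}), we have $\widehat{P\gamma}=i^{-j}P\gamma$, and \eqref{eq:defF} holds for the restriction of $P$ to $\Sp^{d-1}$ with
\begin{align}\label{eq:mult}
 \F_qP=i^{-j}\,\frac{\Gamma(\frac{j+q}2)\,\Gamma(\frac{d-q}2)}{\Gamma(\frac{j+d-q}2)\,\Gamma(\frac q2)}\,P.
\end{align}
This defines $\F_q$ on the space $\mathcal P$ of complex-valued polynomials on $\Sp^{d-1}$. Clearly $\F_q1=1$, and the orthogonality of spherical harmonics gives
\begin{align}\label{eq:symm}
 \int_{\Sp^{d-1}}(\F_qf)\,g\,d\sigma=\int_{\Sp^{d-1}}f\,\F_qg\,d\sigma,\quad f,g\in\mathcal P.
\end{align}

\subsection{An inequality for raywise Gaussians}

Passing from a star body $K$ to the function $\exp(-\rho_K^{-2})$ is a standard tool in the Fourier approach to convexity (see \cite{Koldobsky2005}). We use it in the following form.

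\begin{definition}
 A function $G:\RR^d\setminus\{0\}\to\CC$ is a \emph{raywise Gaussian} if
 \begin{align*}
  G(su)=\omega(u)\exp\left(-\pi s^2/\rho(u)^2\right),\quad s>0,\ u\in\Sp^{d-1},
 \end{align*}
 where $\omega:\Sp^{d-1}\to\Sp^1$ and $\rho:\Sp^{d-1}\to[0,\infty)$ are measurable and $\int\rho^d\,d\sigma=1$. Here, $G(su)=0$ if $\rho(u)=0$.
\end{definition}

\noindent
By polar coordinates, every raywise Gaussian satisfies
\begin{align}\label{eq:norms}
 \int_{\RR^d}|G|^s\,dx=s^{-d/2}=\int_{\RR^d}\gamma^s\,dx,\quad s>0.
\end{align}
For two raywise Gaussians $G$ and $H$, and $t>0$, we will compare
\begin{align*}
 J_{G,H}(t)=\int_{\RR^d}\widehat G(y)\,\overline{H(\sqrt t\,y)}\,dy\quad\text{with}\quad J_0(t)=J_{\gamma,\gamma}(t)=(1+t)^{-d/2}.
\end{align*}
For $t>1$, this can be done pointwise. Let $\theta_G(t)=\|\widehat G\|_{1+t}/\|\gamma\|_{1+t}$.

\begin{lemma}\label{lem:large}
 Suppose that $G,H$ are raywise Gaussians and $t>1$. Then
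 \begin{align*}
  |J_{G,H}(t)|\leq\theta_G(t)J_0(t)\quad\text{and}\quad\theta_G(t)\leq1.
 \end{align*}
 If $\theta_G(t)=1$, then, up to null sets, the function $\omega$ of $G$ is constant and its function $\rho$ is the radial function of an origin-symmetric ellipsoid.
\end{lemma}
\begin{proof}
 The exponent conjugate to $1+t$ is $1+1/t\in(1,2)$. Since $|H(\sqrt t\,y)|=|H(y)|^t$, H\"older's inequality and \eqref{eq:norms} yield
 \begin{align*}
  |J_{G,H}(t)|\leq\|\widehat G\|_{1+t}\|H\|_{1+t}^t=\theta_G(t)\|\gamma\|_{1+t}^{1+t}=\theta_G(t)J_0(t).
 \end{align*}
 By \eqref{eq:norms}, $\|G\|_{1+1/t}=\|\gamma\|_{1+1/t}$, so Theorem~\ref{thm:Beckner} gives $\theta_G(t)\leq1$. In the case of equality, it shows that, for almost every $u$,
 \begin{align*}
  \omega(u)\exp\left(-\pi s^2/\rho(u)^2\right)=\lambda\exp\left(s\ell(u)-\pi s^2|Au|^2\right)
 \end{align*}
 for almost all $s>0$, and then, by continuity, for all $s>0$. Comparing the Taylor coefficients at $s=0$, we get $\omega(u)=\lambda$, $\ell(u)=0$ and $\rho(u)=|Au|^{-1}$.
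\end{proof}

For $t<1$, Theorem~\ref{thm:Beckner} is not available. The next lemma replaces it by a comparison on average.

\begin{lemma}\label{lem:average}
 Suppose that $G,H$ are raywise Gaussians and $-\infty<q<d/2$. Then
 \begin{align*}
  \int_0^\infty\left(J_0(t)-\Re J_{G,H}(t)\right)\min\{t^{(d-q)/2},t^{q/2}\}\,\frac{dt}t\geq0,
 \end{align*}
 and the integral converges absolutely.
\end{lemma}
\begin{proof}
 The dilations $(D_t\phi)(y)=t^{d/4}\phi(\sqrt t\,y)$, $t>0$, form a strongly continuous group of unitary operators on $L_2(\RR^d)$. Let $\beta=d/4-q/2>0$ and define
 \begin{align*}
  Q(\phi,\psi)=\int_0^\infty(\phi,D_t\psi)\min\{t^\beta,t^{-\beta}\}\,\frac{dt}t,\quad\phi,\psi\in L_2(\RR^d).
 \end{align*}
 This integral converges absolutely, and the form $Q$ is Hermitian and positive semi-definite. Indeed, for $R\phi=\int_0^1s^{\beta-1}D_s\phi\,ds$, the substitution $s'=ts$ gives
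 \begin{align*}
  (R\phi,R\psi)&=\int_0^1\!\int_0^1(ss')^{\beta}(\phi,D_{s'/s}\psi)\frac{ds'}{s'}\frac{ds}s\\
  &=\int_0^\infty t^\beta(\phi,D_t\psi)\int_0^{\min\{1,1/t\}}s^{2\beta}\frac{ds}s\frac{dt}t=\frac{1}{2\beta}Q(\phi,\psi).
 \end{align*}

 The argument of $G$ is constant on rays, so $G(y)\overline{G(\sqrt t\,y)}=|G(y)|^{1+t}$, and likewise for $H$. By \eqref{eq:norms},
 \begin{align*}
  (G,D_tG)=(H,D_tH)=t^{d/4}J_0(t),
 \end{align*}
 and the right-hand side does not change when $t$ is replaced by $1/t$. As $D_t\widehat G=\widehat{D_{1/t}G}$, Plancherel's theorem shows that $(\widehat G,D_t\widehat G)=t^{d/4}J_0(t)$ as well. The Cauchy--Schwarz inequality for $Q$ now yields
 \begin{align*}
  \Re Q(\widehat G,H)\leq Q(\widehat G,\widehat G)^{1/2}Q(H,H)^{1/2}=\int_0^\infty t^{d/4}J_0(t)\min\{t^\beta,t^{-\beta}\}\frac{dt}t.
 \end{align*}
 This is the claim, because $(\widehat G,D_tH)=t^{d/4}J_{G,H}(t)$, $d/4+\beta=(d-q)/2$ and $d/4-\beta=q/2$.
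\end{proof}

The weight in Lemma~\ref{lem:average} equals $t^{(d-q)/2}$ for $t\leq1$, and is smaller than this power exactly where Lemma~\ref{lem:large} applies. We can therefore add the two estimates.

\begin{proposition}\label{prop:key}
 Suppose that $G$ is a raywise Gaussian and $-\infty<q<d/2$. Then there is $\delta_q(G)\in[0,\infty]$ such that
 \begin{align}\label{eq:key}
  \int_0^\infty\left(J_0(t)-\Re J_{G,H}(t)\right)t^{(d-q)/2}\,\frac{dt}t\geq\delta_q(G)
 \end{align}
 for every raywise Gaussian $H$, the integral being well defined with values in $(-\infty,\infty]$. If $\delta_q(G)=0$, then, up to null sets, the function $\omega$ of $G$ is constant and its function $\rho$ is the radial function of an origin-symmetric ellipsoid.
\end{proposition}
\begin{proof}
 Write
 \begin{align*}
  t^{(d-q)/2}=\min\{t^{(d-q)/2},t^{q/2}\}+\left(t^{(d-q)/2}-t^{q/2}\right)\mathbf 1_{\{t>1\}},
 \end{align*}
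 where the second summand is positive for $t>1$. Applying Lemma~\ref{lem:average} to the first summand and Lemma~\ref{lem:large} to the second, we obtain \eqref{eq:key} with
 \begin{align*}
  \delta_q(G)=\int_1^\infty(1-\theta_G(t))J_0(t)\left(t^{(d-q)/2}-t^{q/2}\right)\frac{dt}t\geq0.
 \end{align*}
 If $\delta_q(G)=0$, then $\theta_G(t)=1$ for some $t>1$, and the last part of Lemma~\ref{lem:large} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{mthm:fourier}}

It remains to identify the integral in \eqref{eq:key} for $q>0$.

\begin{proof}[Proof of Theorem~\ref{mthm:fourier}]
 Put $r=d/(d-q)$ and $a=(d-q)/2$. Let $f\in L_r(\sigma)$ and $g\in\mathcal P$ both have norm $1$ in $L_r(\sigma)$. Write $f=\omega\rho^{2a}$ with $|\omega|=1$ and $\rho\geq0$. Then $\int\rho^d\,d\sigma=1$, so $\omega$ and $\rho$ define a raywise Gaussian $G$. Let $H$ be obtained from $\overline g$ in the same way. We claim that
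 \begin{align}\label{eq:pairing}
  \int_0^\infty J_{G,H}(t)\,t^{a-1}dt=c_0\int_{\Sp^{d-1}}f\,\F_qg\,d\sigma,
 \end{align}
 where $c_0\in(0,\infty)$ depends only on $d$ and $q$.

 To see this, note first that
 \begin{align*}
  \int_0^\infty\overline{H(\sqrt t\,y)}\,t^{a-1}dt=\pi^{-a}\Gamma(a)\,g_{(d-q)}(y),\quad y\neq0,
 \end{align*}
 and that the same holds for the absolute values. Since $g$ is bounded and $0<q<d/2$, the function $g_{(d-q)}$ is integrable on $B^d$ and square-integrable outside of $B^d$, while $\widehat G\in L_\infty\cap L_2$. By Fubini's theorem, the left-hand side of \eqref{eq:pairing} is thus equal to $\pi^{-a}\Gamma(a)\int\widehat G\,g_{(d-q)}\,dy$. Next, \eqref{eq:defF} for $g$ means that
 \begin{align*}
  \int_{\RR^d}\widehat\phi\;g_{(d-q)}\,dy=b_{d,q}\int_{\RR^d}\phi\;(\F_qg)_{(q)}\,dx
 \end{align*}
 for all Schwartz functions $\phi$. As $g_{(d-q)}\in L_1+L_2$ and $(\F_qg)_{(q)}\in L_2+L_\infty$, both sides are continuous in $\phi\in L_1\cap L_2$, so we may take $\phi=G$. Finally, polar coordinates and
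 \begin{align*}
  \int_0^\infty G(su)\,s^{d-q-1}ds=\tfrac12\pi^{-a}\Gamma(a)f(u),\quad u\in\Sp^{d-1},
 \end{align*}
 give \eqref{eq:pairing}.

 The choice $f=g=1$ shows that $c_0=\int_0^\infty J_0(t)t^{a-1}dt$. Hence, Proposition~\ref{prop:key}, applied after multiplying $g$ by a suitable constant of modulus one, yields
 \begin{align*}
  \left|\int_{\Sp^{d-1}}f\,\F_qg\,d\sigma\right|\leq1-\frac{\delta_q(G)}{c_0}.
 \end{align*}
 The right-hand side does not depend on $g$. Since $\mathcal P$ is dense in $L_r(\sigma)$, whose dual is $L_{d/q}(\sigma)$, there is a unique $\F_qf\in L_{d/q}(\sigma)$ satisfying \eqref{eq:symm} for all $g\in\mathcal P$, and
 \begin{align}\label{eq:deficit}
  \|\F_qf\|_{L_{d/q}(\sigma)}\leq1-\delta_q(G)/c_0\leq1.
 \end{align}
 In this way, $\F_q$ extends from $\mathcal P$ to a linear contraction $L_r(\sigma)\to L_{d/q}(\sigma)$. Convergence in $L_1(\sigma)$ implies convergence of the homogeneous extensions as tempered distributions, so \eqref{eq:defF} carries over from $\mathcal P$ to $L_r(\sigma)$. It clearly determines $\F_qf$.

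 If equality holds in \eqref{eq:fourierIneq} for $f$ of norm $1$, then $\delta_q(G)=0$ by \eqref{eq:deficit}, and $f$ has the asserted form by Proposition~\ref{prop:key}. For the converse, we may assume that $E=A^{-1}B^d$ with $|\det A|=1$. The Fourier transform of $|Ax|^{q-d}$ is $b_{d,q}|A^{-T}y|^{-q}$, that is,
 \begin{align}\label{eq:ellipsoid}
  \F_q(\rho_E^{d-q})=\rho_{E^\circ}^q,
 \end{align}
 where $E^\circ=A^TB^d$ is the polar body of $E$. As $V_d(E)=V_d(E^\circ)=\kappa_d$, both sides of \eqref{eq:fourierIneq} are equal to $1$ for $f=\rho_E^{d-q}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mcor:kInt}]
 By \cite[Thm.~4.6]{Koldobsky2005}, if $L$ is the $k$-intersection body of $K$, then $\rho_L^k$ is the Fourier transform of $\rho_K^{d-k}$, up to a factor depending only on $d$ and $k$. Computing this factor for balls, we get $\rho_L^k=\frac{\kappa_{d-k}}{\kappa_k}\F_k(\rho_K^{d-k})$ on $\Sp^{d-1}$. Since $\int\rho_K^d\,d\sigma=V_d(K)/\kappa_d$, and likewise for $L$, the claim is Theorem~\ref{mthm:fourier} for $q=k$.
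\end{proof}

\section{Proof of Theorems~\ref{mthm:complex} and \ref{mthm:real}}

In this section, we represent the transforms behind $\I_p$ and $\I_{C,p}$ as averages of rotated copies of $\F_{-p}$, and deduce the intersection inequalities. The representation is modeled on the one in \cite[Sec.~5]{EH}, with $\F_{-p}$ in place of $\I_p$. This change is what allows for $p<-1$.

\subsection{An integral representation}

To treat both cases at once, let $\KK\in\{\RR,\CC\}$ and $\RR^d=\KK^n$, $n\geq2$, with its $\KK$-valued inner product $x\cdot u$. Let $U=\{c\in\KK:|c|=1\}$, and let $h=|\cdot|$ if $\KK=\RR$, and $h=h_C$, $C\in\Conv(\CC)$, if $\KK=\CC$. For non-zero $p>-\dim_\RR\KK$ and $f\in C(\Sp^{d-1})$, put
\begin{align*}
 (\T_{h,p}f)(u)=\frac{\int_{\Sp^{d-1}}h(v\cdot u)^pf(v)\,d\sigma(v)}{\int_{\Sp^{d-1}}h(v\cdot u)^p\,d\sigma(v)},\quad u\in\Sp^{d-1}.
\end{align*}
The denominator is finite and independent of $u$. If $\I_{h,p}$ stands for $\I_p$ or $\I_{C,p}$, respectively, then polar coordinates give
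\begin{align}\label{eq:volT}
 \frac{V_d(\I_{h,p}K)}{V_d(\I_{h,p}B^d)}=\int_{\Sp^{d-1}}\left(\T_{h,p}\,\rho_K^{d+p}\right)^{-d/p}d\sigma,\quad K\in\Star(\RR^d).
\end{align}

If $C$ is origin-symmetric, $h_C$ is a norm on $\RR^2$. Normed spaces of dimension at most two embed in $L_p$ in the following sense; see \cite[Cors.~6.7 and 6.8, Thm.~6.17]{Koldobsky2005} or \cite[Lem.~5.2]{EH}. For $\KK=\RR$ and $p<0$, this is just the formula for the Fourier transform of $|z|^p$.

\begin{lemma}[\cite{Koldobsky2005}]\label{lem:embed}
 Suppose that $h$ is even and that $-\dim_\RR\KK<p<1$ is non-zero. Then there is a finite, even Borel measure $\nu\geq0$ on $U$ such that, for $p>0$,
 \begin{align}\label{eq:embedPos}
  h(z)^p=\int_U|\langle z,c\rangle|^p\,d\nu(c),\quad z\in\KK,
 \end{align}
 and, for $p<0$ and all Schwartz functions $\phi$ on $\KK$,
 \begin{align}\label{eq:embedNeg}
  \int_\KK h(z)^p\phi(z)\,dz=\int_U\int_0^\infty t^{-p-1}\widehat\phi(tc)\,dt\,d\nu(c).
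 \end{align}
\end{lemma}

\noindent
Equation~\eqref{eq:embedNeg} is usually stated for even $\phi$; for odd $\phi$, both sides vanish. We denote by $\mu=\nu/\nu(U)$ the associated probability measure. If $\KK=\CC$, then
\begin{align}\label{eq:support}
 \supp\mu\not\subseteq\{c,-c\}\quad\text{for every }c\in\Sp^1.
\end{align}
Otherwise, \eqref{eq:embedPos} would give $h(ic)=0$, and \eqref{eq:embedNeg} would make $h^p$ invariant under translations in direction $ic$, although for $p<0$ it is positive and tends to zero at infinity.

\begin{proposition}\label{prop:rep}
 Suppose that $h$ is even and $0<q=-p<\dim_\RR\KK$. Then, for every $f\in C(\Sp^{d-1})$ and almost every $u\in\Sp^{d-1}$,
 \begin{align}\label{eq:rep}
  (\T_{h,p}f)(u)=\int_U(\F_qf)(cu)\,d\mu(c).
 \end{align}
\end{proposition}
\begin{proof}
 Note that $q<d/2$, since $n\geq2$. Let $P$ be a harmonic polynomial, homogeneous of degree $j$, and fix $u\in\Sp^{d-1}$. Then $\phi(z)=\int_{\{x\cdot u=z\}}P\gamma\,dx$ is a Schwartz function on $\KK$. Since $\langle x\cdot u,c\rangle=\langle x,cu\rangle$, Fubini's theorem and Hecke's formula give
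 \begin{align*}
  \widehat\phi(tc)=\widehat{P\gamma}(tcu)=i^{-j}t^je^{-\pi t^2}P(cu),\quad t>0,\ c\in U.
 \end{align*}
 For this $\phi$, the left-hand side of \eqref{eq:embedNeg} is $\int_{\RR^d}h(x\cdot u)^{-q}P(x)\gamma(x)\,dx$. Evaluating the radial integrals on both sides, we obtain
 \begin{align*}
  d\kappa_d\,\frac{\Gamma(\frac{j+d-q}2)}{2\pi^{(j+d-q)/2}}\int_{\Sp^{d-1}}h(v\cdot u)^{-q}P(v)\,d\sigma(v)=i^{-j}\frac{\Gamma(\frac{j+q}2)}{2\pi^{(j+q)/2}}\int_UP(cu)\,d\nu(c).
 \end{align*}
 Dividing by the same identity for $P=1$ and comparing with \eqref{eq:mult} proves \eqref{eq:rep} for $P$, and hence on $\mathcal P$. If polynomials converge uniformly to $f$, then the left-hand sides of \eqref{eq:rep} converge uniformly, and the right-hand sides converge in $L_{d/q}(\sigma)$ by Theorem~\ref{mthm:fourier} and Minkowski's inequality.
\end{proof}

\subsection{The intersection inequalities}

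The left-hand sides of \eqref{eq:complexIneq} and \eqref{eq:realIneq} are invariant under dilations of $K$. In both proofs we may therefore assume that $V_d(K)=\kappa_d$, and we have to show that the quotient in \eqref{eq:volT} is at most $1$.

\begin{proof}[Proof of Theorem~\ref{mthm:real}]
 If $K$ is an origin-symmetric ellipsoid of volume $\kappa_d$, a linear change of variables gives
 \begin{align}\label{eq:IpEll}
  \rho_{\I_pK}(u)/\rho_{\I_pB^d}(u)=\rho_{K^\circ}(u),\quad u\in\Sp^{d-1},
 \end{align}
 so equality holds in \eqref{eq:realIneq}.

 Let $K$ be arbitrary and assume first that $q=-p\in(0,1)$. The function $f=\rho_K^{d-q}$ has norm $1$ in $L_{d/(d-q)}(\sigma)$. By Proposition~\ref{prop:rep} for $\KK=\RR$, Minkowski's inequality and Theorem~\ref{mthm:fourier},
 \begin{align*}
  \|\T_{h,p}f\|_{L_{d/q}(\sigma)}\leq\|\F_qf\|_{L_{d/q}(\sigma)}\leq1,
 \end{align*}
 and the last inequality is strict unless $K$ is an origin-symmetric ellipsoid. In view of \eqref{eq:volT}, this is the claim.

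 Now let $0<p<1$, and let $L\in\Star(\RR^d)$ have volume $\kappa_d$. The raywise Gaussians $G=\exp(-\pi\rho_K^{-2})$ and $H=\exp(-\pi\rho_L^{-2})$ are probability densities by \eqref{eq:norms}, so
 \begin{align*}
  t^{-d/2}-\Re J_{G,H}(t)=t^{-d/2}\int_{\RR^d}\int_{\RR^d}\left(1-\cos\frac{2\pi\langle x,y\rangle}{\sqrt t}\right)G(x)H(y)\,dx\,dy.
 \end{align*}
 The integral $\int_0^\infty(1-\cos(2\pi s/\sqrt t))\,t^{p/2-1}dt$ is a finite, positive multiple of $|s|^p$. By Fubini's theorem and polar coordinates, we conclude that
 \begin{align*}
  \int_0^\infty\left(t^{-d/2}-\Re J_{G,H}(t)\right)t^{(d+p)/2}\,\frac{dt}t=c_1\int_L\int_K|\langle x,y\rangle|^p\,dx\,dy,
 \end{align*}
 where $c_1>0$ depends only on $d$ and $p$. We subtract the same identity for $K=L=B^d$ and apply Proposition~\ref{prop:key} with $q=-p$, which gives
 \begin{align}\label{eq:moment}
  \int_L\int_K|\langle x,y\rangle|^p\,dx\,dy\geq\int_{B^d}\int_{B^d}|\langle x,y\rangle|^p\,dx\,dy,
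 \end{align}
 with strict inequality unless $K$ is an origin-symmetric ellipsoid. Choose $L=\lambda\I_pK$, where $\lambda^d=\kappa_d/V_d(\I_pK)$. Then the left-hand side of \eqref{eq:moment} equals
 \begin{align*}
  \lambda^p\int_L\rho_L(y)^{-p}dy=\frac{d\kappa_d}{d+p}\left(\frac{\kappa_d}{V_d(\I_pK)}\right)^{p/d},
 \end{align*}
 and the right-hand side is the same expression for $K=B^d$. Hence $V_d(\I_pK)\leq V_d(\I_pB^d)$, with the asserted cases of equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:complex}]
 Let $d=2n$ and $h=h_C$, and define a function on $\Sp^{d-1}$ by
 \begin{align*}
  \Psi=\F_{-p}(\rho_K^{d+p})\quad\text{if }p<0,\qquad\Psi=\left(\rho_{\I_pK}/\rho_{\I_pB^d}\right)^{-p}\quad\text{if }p>0.
 \end{align*}
 For almost every $u$, we have $(\T_{h,p}\,\rho_K^{d+p})(u)=\int_{\Sp^1}\Psi(cu)\,d\mu(c)$. This is Proposition~\ref{prop:rep} if $p<0$, and follows from \eqref{eq:embedPos} and Fubini's theorem if $p>0$. The function $s\mapsto|s|^{-d/p}$ is convex on $\CC$ if $p<0$, and strictly convex on $(0,\infty)$ in both cases. Therefore \eqref{eq:volT}, Jensen's inequality and the invariance of $\sigma$ imply
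 \begin{align}\label{eq:chain}
  \frac{V_d(\I_{C,p}K)}{V_d(\I_{C,p}B^d)}=\int_{\Sp^{d-1}}\left|\int_{\Sp^1}\Psi(cu)\,d\mu(c)\right|^{-d/p}d\sigma(u)\leq\int_{\Sp^{d-1}}|\Psi|^{-d/p}d\sigma\leq1,
 \end{align}
 where the last step is Theorem~\ref{mthm:fourier} for $p<0$ and Theorem~\ref{mthm:real} for $p>0$. This proves \eqref{eq:complexIneq}.

 Equality holds in the last step of \eqref{eq:chain} exactly if $K$ is an origin-symmetric ellipsoid. In this case, $\Psi=\rho_{K^\circ}^{-p}$ by \eqref{eq:ellipsoid} and \eqref{eq:IpEll}, which is positive and continuous. By strict convexity, equality in Jensen's inequality then holds exactly if
 \begin{align}\label{eq:inv}
  \rho_{K^\circ}(cu)=\rho_{K^\circ}(c'u)\quad\text{for all }c,c'\in\supp\mu\text{ and }u\in\Sp^{d-1}.
 \end{align}
 Hermitian ellipsoids satisfy \eqref{eq:inv}. Conversely, \eqref{eq:inv} and \eqref{eq:support} show that the real quadratic form $\rho_{K^\circ}^{-2}$ is invariant under multiplication by some $c\in\Sp^1\setminus\{\pm1\}$. Write it as the sum of a Hermitian form and $\Re S$, where $S$ is a complex quadratic form on $\CC^n$. The invariance means that $\Re((c^2-1)S)=0$, and since $c^2\neq1$, this forces $S=0$. Thus $K^\circ$, and with it $K$, is a Hermitian ellipsoid.
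\end{proof}

\subsection{Counterexamples for non-symmetric $C$}\label{sec:counterIneq}

We finally show that Theorem~\ref{mthm:complex} does not extend to all $C\in\Conv(\CC)$. The assumption of the next proposition holds, for every $p$, for the disk $C=\DD+\frac12$, since $h_C(c)^p=(1+\frac12\Re c)^p$ is strictly monotone in $\Re c$.

\begin{proposition}
 Suppose that $-2<p<1$ is non-zero and that $C\in\Conv(\CC)$ satisfies $\int_{\Sp^1}h_C(c)^p\,c\,dc\neq0$. If $n$ is large enough, then \eqref{eq:complexIneq} fails for some star bodies arbitrarily close to $B^{2n}$.
\end{proposition}
\begin{proof}
 Let $d=2n$, $h=h_C$ and $Y(v)=\Re v_1$. For $u\in\Sp^{d-1}$, write $v=zu+v'$ with $z=v\cdot u$. Under $\sigma$, the component $v'$ has conditional mean zero given $z$. The variable $z$ is rotation invariant, with moments $m_s=\int|z|^sd\sigma=\Gamma(n)\Gamma(1+\frac s2)/\Gamma(n+\frac s2)$, $s>-2$. Consequently,
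 \begin{align*}
  (\T_{h,p}Y)(u)=\Re(\eta u_1),\quad\text{where}\quad\eta=\frac{m_{p+1}}{m_p}\cdot\frac{\int_{\Sp^1}h_C(c)^p\,c\,dc}{\int_{\Sp^1}h_C(c)^p\,dc},
 \end{align*}
 and $n|\eta|^2$ has a positive limit as $n\to\infty$. Define $K_\varepsilon$ by $\rho_{K_\varepsilon}^{d+p}=1+\varepsilon Y$. The functions $Y$ and $\T_{h,p}Y$ have mean zero and second moments $1/d$ and $|\eta|^2/d$. Expanding \eqref{eq:volT} and $V_d(K_\varepsilon)/\kappa_d=\int(1+\varepsilon Y)^{d/(d+p)}d\sigma$ in $\varepsilon$, we find that the left-hand side of \eqref{eq:complexIneq} for $K_\varepsilon$, divided by the right-hand side, is
 \begin{align*}
  1+\frac{\varepsilon^2}2\left(\frac{(d+p)|\eta|^2}{p^2}-\frac1{d+p}\right)+O(\varepsilon^3).
 \end{align*}
 For large $n$, the coefficient of $\varepsilon^2$ is positive.
\end{proof}

\end{document}
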